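\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\G}{\Gamma}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
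\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\gr}{graph}

\title{Finiteness of Shimura curves with exceptional automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Kontogeorgis and Rotger that, over all totally real fields
together, only finitely many congruence Shimura curves have an automorphism which does not
come from an isometry of the hyperbolic plane.
\end{abstract}

\maketitle

\section{Introduction}

A lattice $\G<\PSL_2(\RR)$ determines a compact Riemann surface $X_\G$, obtained from
$\HH^2/\G$ by forgetting the cone points and filling in the cusps. A holomorphic map
$X_\G\to X_{\G'}$ is \emph{modular} if it is induced by some $\alpha\in\PSL_2(\RR)$ with
$\alpha\G\alpha^{-1}\le\G'$. The modular automorphisms of $X_\G$ form the group $N(\G)/\G$,
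where $N(\G)$ is the normalizer, and the other automorphisms are called \emph{exceptional}.
Kontogeorgis and Rotger conjectured that only finitely many congruence groups $\G$, up to
conjugacy, give a curve with an exceptional automorphism \cite[Conjecture 1.1]{KR}. Here the
totally real field, the quaternion algebra and the level are all allowed to vary; the
definitions are recalled in Section~\ref{sec:area}. Our main theorem (Theorem~\ref{main})
proves this conjecture. It shows more generally that there are absolute constants $g_0$ and
$\epsilon>0$ such that a non-constant map between two congruence curves over the same field
is modular whenever its target has genus $g'\ge g_0$ and its degree is at most
$(g')^{\epsilon}$.

The earlier results concern particular families over $\QQ$. Among the curves $X_0(N)$ of
genus at least $2$, exceptional automorphisms occur only for $N=37,63,108$, by work of Ogg
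\cite{Ogg}, Kenku--Momose \cite{KM}, Elkies \cite{El} and Harrison \cite{Ha}.
Dose--Lido--Mercuri excluded them for Cartan modular curves of level at least $10^{400}$
\cite{DLM1}, and recently for geometrically connected modular curves of prime level greater
than $311$ \cite{DLM2}. For the Shimura curves $X_0^D(N)$ of genus at least $2$ with $N$
square-free, the Atkin--Lehner group has index at most $2$ in the automorphism group
\cite{KR}, and the index has been computed to be $1$ in most cases with $DN\le10^4$
\cite{MPSS}. Isomorphisms between Atkin--Lehner quotients of these curves are studied in
\cite{APS}. Larger fields produce exceptions of their own: Demb\'el\'e found one of genus
$16$ over a field of degree $8$ \cite{De}.

As in \cite{KM,BH,DLM1}, we show that a map commutes with a Hecke correspondence, first on
Jacobians and then on divisors. The second step rests on the eigenvalue inequality of
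Yang--Yau and Li--Yau together with the spectral gap of congruence groups, a combination
used by Zograf \cite{Zo}, Abramovich \cite{Ab} and Long--Maclachlan--Reid \cite{LMR}. For the
first step, earlier proofs control the field of definition of the map. We use instead
Ihara's theorem \cite{Ih1,Ih2} that modulo a good prime of norm $q$, a Shimura curve has a
Frobenius map with at least $(q-1)(g-1)$ fixed points. A positivity argument like that of
Drinfeld--Vl\u{a}du\c{t} \cite{DV} shows that there is room for only one such map once $g$
exceeds a constant times $q^2$. It remains to find a good prime of norm well below
$\sqrt g$. This is easy over a fixed field. When the degree $n$ of the field grows, the genus
may be only exponential in $n$, and so may the norms of the primes above $2,3,5,\dots$. We
obtain the prime from the functional equation of the Dedekind zeta function, using a theorem
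of Zimmert \cite{Zi} to control the class group. No unproved hypothesis is needed.

In the last section we treat maps between curves over two different fields, where our bound
on the genus does depend on the degrees of the fields.

\section{Congruence groups and area bounds}\label{sec:area}

Let $F\subset\RR$ be a totally real field of degree $n$ and discriminant $D$, with ring of
integers $\fo$. Let $B$ be a quaternion algebra over $F$ which is split at the given real
place and ramified at the others. An isomorphism $B\otimes_F\RR\cong M_2(\RR)$ gives a
homomorphism $P:B^+\to\PSL_2(\RR)$, where $B^+$ consists of the elements of totally positive
reduced norm. A superscript $1$ denotes elements of reduced norm $1$, and a hat denotes
finite adeles. The letter $C_0$ stands for positive absolute constants, which may change from
line to line.

A \emph{congruence group over $F$} is a discrete group $\G<\PSL_2(\RR)$ which contains
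$P(\OO^1\cap(1+N\OO))$ for some such $B$, some maximal order $\OO\subset B$ and some integer
$N\ge1$. It lies in the commensurator $P(B^+)$ \cite{Bo}, and $F$ is its invariant trace
field. The \emph{genus} of $\G$ is that of $X_\G$. We write $\gon(X)$ for the least degree of
a non-constant meromorphic function on $X$.

\begin{theorem}[\cite{Zo,Ab,LMR}]\label{spectral}
If $\G$ is a congruence group, then $\Area(\HH^2/\G)\le\frac{128\pi}{3}\gon(X_\G)$.
\end{theorem}

\begin{proof}
This is the conformal volume argument of Li--Yau \cite{LY} (see \cite[Section 4]{Ag} for
orbifolds). Given a holomorphic map $X_\G\to S^2\subset\RR^3$ of degree $d$, compose it with
a M\"obius transformation so that its three coordinates have mean zero for the hyperbolic
area. Their squares sum to $1$ and their Dirichlet energies sum to $8\pi d$, so
$\lambda_1\Area(\HH^2/\G)\le8\pi d$. For congruence groups $\lambda_1\ge3/16$, by Selberg,
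Gelbart--Jacquet and Jacquet--Langlands; see \cite{Vi}.
\end{proof}

We have $\gon(X_\G)\le g+1$ and $\Area(\HH^2/\G)\ge4\pi(g-1)$. So if $\G$ has genus $g\ge2$,
then
\begin{equation}\label{gon}
\Area(\HH^2/\G)\le64\pi g,\qquad \gon(X_\G)\ge\tfrac{3}{32}(g-1).
\end{equation}

Let $\G^1=\{b\in B^1: Pb\in\G\}$, and let $K$ be its closure in $\hat B^1$. By strong
approximation, $K$ is compact and open and $\G^1=B^1\cap K$. We may change the maximal order
so that $K\le\hat\OO^1$. Write $K_\fp\le\OO^1_\fp$ for the projection of $K$ at a prime $\fp$.

\begin{definition}
A prime $\fp$ of $F$ is \emph{good} for $\G$ if $B$ is split at $\fp$ and $K$ contains the
direct factor $\OO_\fp^1\cong\SL_2(\fo_\fp)$ of $\hat\OO^1$. The remaining primes form a
finite set $S(\G)$.
\end{definition}

Put $c(2)=c(3)=1$, and $c(r)=\lfloor(r+3)/2\rfloor$ for prime powers $r\ge4$.

\begin{lemma}\label{index}
$\displaystyle[\hat\OO^1:K]\prod_{\fp\text{ ramified in }B}(\N\fp-1)\ \ge\prod_{\fp\in S(\G)}c(\N\fp)$.
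\end{lemma}

\begin{proof}
Since $r-1\ge c(r)$, only split primes of norm $r\ge4$ need attention. For such a prime,
$\OO^1_\fp$ is perfect, and is an extension of the simple group $L_\fp=\PSL_2(\FF_r)$ by a
prosolvable group. So $L_\fp$ is its only simple quotient, and every non-trivial finite
quotient of $\OO^1_\fp$ maps onto $L_\fp$. By Dickson's classification, a proper subgroup of
$L_\fp$ has index at least $r$, or at least $6$ if $r=9$, and hence at least $c(r)$.

Suppose that $K_\fp$ has index $d>1$ in $\OO^1_\fp$. The permutation group induced on the $d$
cosets maps onto $L_\fp$. Take a minimal subgroup of it which still maps onto $L_\fp$, and a
point moved by this subgroup. The stabilizer of that point in the subgroup maps to a proper
subgroup of $L_\fp$ of index at most $d$. Thus $d\ge c(r)$.

Let $E$ be the set of split primes $\fp\in S(\G)$ with $\N\fp\ge4$ and $K_\fp=\OO^1_\fp$. It
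remains to show that $[\prod K_\fq:K]\ge\prod_{\fp\in E}\N\fp$. The good factors split off
from $K$, so we regard $K$ as a subgroup of $\prod_{\fq\in S(\G)}K_\fq$. For $\fp\in E$, we
claim that the surjection $\pi_\fp:K\to L_\fp$ factors through $K_\fq$ for some
$\fq\ne\fp$ (compare \cite{Ri}). If not, the kernel of each $K\to K_\fq$ with $\fq\neq\fp$
maps onto $L_\fp$. Taking iterated commutators, so does the intersection $K\cap\OO^1_\fp$ of
these kernels. This intersection is normal in $\OO^1_\fp$, with perfect and prosolvable
quotient. So it equals $\OO^1_\fp$, and $\fp$ is good, a contradiction.

Divide $E$ into classes according to $\ker\pi_\fp$. If $\fp$ is alone in its class, then the
prime $\fq$ just found is not in $E$. Form $E_0$ by deleting one prime from each class with
more than one member. For each $\fp\in E_0$, the map $\pi_\fp$ factors through some $K_\fq$
with $\fq\notin E_0$. Therefore
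\[
\Big[\prod K_\fq:K\Big]\ge\prod_{\fp\in E_0}|L_\fp|\ge\prod_{\fp\in E}|L_\fp|^{1/2}
\ge\prod_{\fp\in E}\N\fp.\qedhere
\]
\end{proof}

For a finite set $S$ of primes, let $h_S$ be the order of the quotient of the class group
$\Cl$ of $F$ by the classes of the primes in $S$. Put $a=4\sqrt2\,\pi^2<55.84$.

\begin{lemma}\label{area}
Let $\G$ be a congruence group of genus $g\ge2$, and let $S\supseteq S(\G)$ be finite. Then
\begin{equation}\label{fine}
8g\ \ge\ \frac{D^{3/2}\,\zeta_F(2)}{a^n\,2^{|S|}\,h_S}\prod_{\fp\in S(\G)}c(\N\fp).
\end{equation}
Moreover,
\begin{equation}\label{crude}
\log D+\sum_{\fp\in S(\G)}\log\N\fp\ \le\ C_0(n+\log g).
\end{equation}
\end{lemma}

\begin{proof}
The covolume of $P(\OO^1)$ is
$8\pi D^{3/2}\zeta_F(2)(4\pi^2)^{-n}\prod(\N\fp-1)$, the product being over the primes
ramified in $B$ \cite{Bo}. Also $[P(\OO^1):P(\G^1)]=[\hat\OO^1:K]$. By \eqref{gon} and
Lemma~\ref{index}, inequality \eqref{fine} will follow from
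\[
[\G:P(\G^1)]\le2^{n/2+|S|}h_S .
\]
Let $V_S\le F^\times/F^{\times2}$ consist of the classes of even valuation outside $S$, and
let $V_S^+$ be the subgroup of totally positive classes. The group $\G$ normalizes $K$. So at
a good prime $\fp$ it normalizes $\SL_2(\fo_\fp)$, and its reduced norms have even valuation
there. Thus $\nrd$ embeds $\G/P(\G^1)$ in $V_S^+$.

We have $|V_\emptyset|=2^n|\Cl/2\Cl|$, and there is an exact sequence
\[
1\to V_\emptyset^+\to V_\emptyset\to\{\pm1\}^n\to\Cl^+/2\Cl^+\to\Cl/2\Cl\to1,
\]
where $\Cl^+$ is the narrow class group. Hence $|V_\emptyset^+|=|\Cl^+/2\Cl^+|$. By the
theorem of Armitage--Fr\"ohlich and Oriat (see \cite{DuV}), the $2$-ranks of $\Cl^+$ and
$\Cl$ differ by at most $n/2$, so $|V_\emptyset^+|\le2^{n/2}|\Cl/2\Cl|$. Valuations embed
$V_S^+/V_\emptyset^+$ in the kernel of $(\ZZ/2)^S\to\Cl/2\Cl$, which has order at most
$2^{|S|}h_S/|\Cl/2\Cl|$. This proves \eqref{fine}.

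Now take $S=S(\G)$. Every ideal class contains an integral ideal of norm at most $\sqrt D$,
so $h_S\le D\zeta_F(2)$. We have $c(r)/2\ge r^{1/4}$ for $r\ge4$ and $c(r)/2\ge r^{1/4}/3$
for $r\le3$, and at most $2n$ primes have norm at most $3$. So \eqref{fine} gives
$D^{1/2}\prod_{\fp\in S}\N\fp^{1/4}\le8g(9a)^n$, which implies \eqref{crude}.
\end{proof}

\section{Good primes of small norm}

The next lemma says that a finite Euler product cannot approximate $\zeta_F$ too well,
because it does not satisfy the functional equation. It is in the spirit of Zimmert's method
\cite{Zi}, which was adapted to the least norm of a proper ideal in \cite{PS}. The numbers
$\nu_r$ are modelled on the invariants of Tsfasman--Vl\u{a}du\c{t} \cite{TV}.

\begin{lemma}\label{zeta}
Consider a sequence of totally real fields $F$ with $n\to\infty$ and
$D^{1/n}\to\delta<\infty$, and sets $S$ of $O(n)$ primes of $F$. Let $q$ be the least norm of
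a prime outside $S$. Suppose that $q\to\infty$, that $q^{2/n}\to\xi<\infty$, and that
$\frac1n\#\{\fp\in S:\N\fp=r\}\to\nu_r$ for each prime power $r$. For $s>0$ put
\[
m(s)=\frac s2\log\frac\delta\pi+\log\Gamma\Big(\frac s2\Big)-\sum_r\nu_r\log(1-r^{-s}).
\]
Then $m$ attains its minimum at a point $s_0\in(0,1]$, and for every $\sigma>1$,
\[
\frac{\sigma-1}{2}\log\xi\le m(\sigma)-m(s_0).
\]
\end{lemma}

\begin{proof}
Write the completed zeta function of $F$ as $\Lambda(s)=\gamma(s)\zeta^S(s)$, where
\[
\gamma(s)=D^{s/2}\big(\pi^{-s/2}\Gamma(s/2)\big)^n\prod_{\fp\in S}(1-\N\fp^{-s})^{-1},
\qquad \zeta^S(s)=\sum_{(\fa,S)=1}\N\fa^{-s}.
\]
At most $n$ primes have any given norm, so for fixed $s>1$,
\begin{equation}\label{tail}
0\le\log\zeta^S(s)\le2n\sum_{k\ge q}k^{-s}=o(n).
\end{equation}
Since $|S|=O(n)$, we have $\sum\nu_r<\infty$ and $\frac1n\log\gamma(s)\to m(s)$ for each
$s>0$. The function $m$ is analytic, $m''>0$, $m'''<0$, and $m'$ maps $(0,\infty)$ onto
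$\RR$. By the Hadamard factorization, $s(s-1)\Lambda(s)$ increases for $s>1$. So by
\eqref{tail}, $m$ is non-decreasing there, and its unique minimum $s_0$ lies in $(0,1]$.

Let $w(t)$ be the function with $\int_0^\infty w(t)t^s\,dt/t=\gamma(s)$ for $s>0$. It is the
multiplicative convolution of $2e^{-\pi t^2}$ with a positive measure, so it is positive and
decreasing. In particular
\begin{equation}\label{markov}
w(t)\le s\,\gamma(s)\,t^{-s}\qquad(s,t>0).
\end{equation}
Put $W(u)=e^{u/2}w(e^u)$ and $\Theta(u)=e^{u/2}\sum_{(\fa,S)=1}w(e^u\N\fa)$. Hecke's
functional equation for $\Lambda$ is equivalent to
\begin{equation}\label{hecke}
\Theta(-u)-\Theta(u)=2\varrho\sinh(u/2),
\end{equation}
where $\varrho>0$ is the residue of $\Lambda$ at $1$.

We claim that for each real $x$,
\begin{equation}\label{ldp}
\tfrac1n\log W(nx)\to I(x):=\min_{s>0}\big(m(s)-(s-\tfrac12)x\big).
\end{equation}
The upper bound is \eqref{markov}. For the lower bound, take $\eta>0$ and choose $s$ with
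$m'(s)=x+\eta$. The probability measure $w(t)t^s\,dt/(t\gamma(s))$ has $z$-th moment
$\gamma(s+z)/\gamma(s)$. By Markov's inequality for small $z$ of either sign, it eventually
gives mass at least $\frac12$ to the interval $nx\le\log t\le n(x+2\eta)$. As $w$ decreases,
\[
\tfrac12\gamma(s)\le2n\eta\,w(e^{nx})\,e^{ns(x+2\eta)}.
\]
Letting $n\to\infty$ and then $\eta\to0$ proves \eqref{ldp}. The function $I$ is analytic
and $I(0)=m(s_0)$. At the point $x=m'(s)$ we have $I''=-1/m''(s)<0$ and
$I'''=m'''(s)/m''(s)^3\ne0$.

By \eqref{markov}, for $1<s<\sigma$,
\[
0\le\Theta(u)-W(u)\le\sigma\gamma(\sigma)\,e^{(1/2-\sigma)u}\,q^{s-\sigma}\zeta^S(s).
\]
Suppose that the inequality of the lemma fails. Taking $s$ close to $1$ and using
\eqref{tail}, we see that $\Theta(nx)-W(nx)$ is exponentially smaller than $W(nx)$ for all
small $|x|$. So $\frac1n\log\Theta(nx)\to I(x)$ for these $x$. Since $I'''(0)\ne0$, the
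analytic function $I(x)-I(-x)$ is not identically zero. So there are $x_0>0$ and
$\tau\in\{\pm1\}$ with $I(\tau x)>I(-\tau x)$ for $0<x<x_0$. After decreasing $x_0$,
equation \eqref{hecke} at $u=nx$ gives
\[
\tfrac1n\log\varrho\to I(\tau x)-x/2\qquad(0<x<x_0).
\]
The left side does not depend on $x$. This contradicts $I''<0$.
\end{proof}

We also need the following result. The constant in \cite{Zi} is asymptotic to
$4\pi e^{1+\gamma_0}=60.8\ldots$, where $\gamma_0$ is Euler's constant.

\begin{theorem}[Zimmert \cite{Zi}; see also {\cite[Section 5]{PS}}]\label{zimmert}
If $F$ is totally real of sufficiently large degree $n$, then at least half of its ideal
classes contain an integral ideal of norm at most $(D/60^n)^{1/2}$. In particular $D\ge60^n$.
\end{theorem}

\begin{theorem}\label{prime}
There are absolute constants $M_0$ and $\epsilon\in(0,1)$ with the following property. Let
$\G,\G'$ be congruence groups over the same field, of genera $g,g'\ge2$, and suppose that
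$M=\max(g,g')\ge M_0$. Then some prime $\fp$ which is good for both groups satisfies
$(\N\fp)^2\le M^{1-\epsilon}$.
\end{theorem}

\begin{proof}
Let $S=S(\G)\cup S(\G')$, and let $q$ be the least norm of a prime outside $S$. If the theorem
is false, there is a sequence of pairs with $M\to\infty$ and $q^2\ge M^{1-o(1)}$. In
particular $q\to\infty$.

If all the primes above a rational prime $p$ lie in $S$, then
$n\log p\le v_p(D)\log p+\sum_{\fp\mid p}\log\N\fp$, because the different is divisible by
$\fp^{e-1}$ when $\fp$ has ramification index $e$. Let $p_0$ be the least rational prime lying
under a prime outside $S$. By \eqref{crude}, $n\sum_{p<p_0}\log p\le C_0(n+\log M)$. So
Chebyshev's estimate gives
\[
q\le p_0^n\le\big(C_0(1+n^{-1}\log M)\big)^n.
\]
If $n^{-1}\log M$ were unbounded, we would have $q=M^{o(1)}$ along a subsequence. Hence
$\log M=O(n)$. It follows that $n\to\infty$, and that $\log q$, $\log D$, $\log h_S$ and $|S|$
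are all $O(n)$. Pass to a subsequence for which the limits $\delta$, $\xi$, $\nu_r$ of
Lemma~\ref{zeta} exist, and for which $M^{1/n}\to\mu$ and $h_S^{1/n}\to h$. Then
$\delta\ge60$ and $\xi\ge\mu$. We shall show that $\xi<\mu$.

Apply \eqref{fine} to both groups with this set $S$, and take the geometric mean. Keeping only
the Euler factors of $\zeta_F(2)$ at $S$, we get
\[
8M\ge\frac{D^{3/2}}{a^nh_S}\prod_{\fp\in S}b(\N\fp),\qquad
b(r)=\frac{\sqrt{c(r)}}{2(1-r^{-2})}.
\]
Here $b(2)=\frac23$, $b(3)=\frac9{16}$, $b(4)>0.92$, and $b(r)\ge1$ for $r\ge5$. Therefore
\begin{equation}\label{mu}
\mu\ge\frac{\beta\,\delta^{3/2}}{a\,h},\qquad\text{where }\
\beta=b(2)^{\nu_2}b(3)^{\nu_3}b(4)^{\nu_4}.
\end{equation}
Since $\nu_2+\nu_4\le1$ and $\nu_3\le1$, we have $\beta\ge\frac38$.

Put $y=(D/60^n)^{1/2}$. By Theorem~\ref{zimmert}, $h_S$ is at most twice the number of
integral ideals prime to $S$ of norm at most $y$. So $h_S\le2y^s\zeta^S(s)$ for all $s>1$,
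and \eqref{tail} gives $h\le(\delta/60)^{1/2}$. If $q\le y$ infinitely often, then
\[
\xi\le\frac{\delta}{60}<\frac{3\sqrt{60}}{8a}\,\delta\le\mu,
\]
as required. So we may assume that $q>y$. Then $h_S\le2$, so $h=1$.

Put $\ell=\log(\delta/\pi)$. For $z>0$ we have $\Gamma(1+z)>0.885$ and $e^{\ell z}/z\ge e\ell$,
so $e^{\ell z}\Gamma(z)\ge2.4\,\ell$. Since $s_0\le1$, it follows that
\[
e^{m(s_0)}\ge2.4\,\ell\prod_r(1-r^{-1})^{-\nu_r}.
\]

Case $60\le\delta\le400$: We have $(r/(r+1))^2\le b(r)$ for $r=2,3,4$. So Lemma~\ref{zeta}
with $\sigma=2$ gives
\[
\xi\le\Big(\frac{\delta}{2.4\,\pi\ell}\Big)^2\prod_r\Big(\frac r{r+1}\Big)^{2\nu_r}
\le\frac{\beta\,\delta^2}{56.8\,\ell^2}.
\]
The function $\ell-\delta^{1/4}$ is concave in $\log\delta$. It is positive at $\delta=60$,
where $\ell>2.94$ and $\delta^{1/4}<2.79$, and at $\delta=400$, where $\ell>4.84$ and
$\delta^{1/4}<4.48$. So $\xi\le\beta\delta^{3/2}/56.8<\mu$ by \eqref{mu}.

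Case $\delta>400$: We have $r^2/(r^2+r+1)\le b(r)$ for $r=2,4$, while for $r=3$ the left side
is $\frac{16}{13}b(3)$. So Lemma~\ref{zeta} with $\sigma=3$ gives
\[
\xi\le\frac{\delta^{3/2}}{4.8\,\pi\ell}\prod_r\Big(\frac{r^2}{r^2+r+1}\Big)^{\nu_r}
\le\frac{\beta\,\delta^{3/2}}{3.9\,\pi\ell}.
\]
Since $\ell>4.84$, we get $\xi\le\beta\delta^{3/2}/59<\mu$.
\end{proof}

\section{Frobenius maps with many fixed points}

In this section curves are smooth, projective and connected, and all curves and morphisms are
over $\overline\FF_p$.

\begin{definition}
Let $C$ be a curve of genus $g\ge2$, and let $q>1$ be a power of $p$. An \emph{Ihara map of
norm $q$} is a purely inseparable morphism $\Phi:C\to C$ of degree $q^2$ with at least
$(q-1)(g-1)$ fixed points.
\end{definition}

For fixed $q$ and large $g$, such a map asymptotically attains the bound of \cite{DV}. That
bound comes from the positivity of the Gram matrix of the powers of $\Phi$ (see \cite{HP}).
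With two different Ihara maps, positivity fails.

\begin{lemma}\label{frob}
Let $C,C'$ be curves of genera $g,g'\ge2$, with Ihara maps $\Phi,\Phi'$ of norms $q,q'$. Let
$f:C\to C'$ have degree $d\ge1$, where $g-1\ge d(g'-1)$. Suppose that $f\Phi\ne\Phi'f$. Then
\begin{enumerate}
\item[(a)] $g'\le\max(q,q')^{410}$;
\item[(b)] if $q=q'\ge16$, then $g'\le192\,q^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J,J'$ be the Jacobians. By Weil's theorem, the form
$\langle\alpha,\beta\rangle=\Tr(\alpha\beta^\dagger)$ on $\Hom(J,J')\otimes\RR$ is positive
definite, where $\dagger$ is the dual for the canonical polarizations and the trace is taken
on a Tate module of $J'$. A non-constant map $u:C\to C'$ gives a unit vector
$e(u)=u_*/\sqrt{2g'\deg u}$. If two distinct maps $u,v$ agree at $N(u,v)$ points, counted with
multiplicity, then the Lefschetz formula reads
\begin{equation}\label{lef}
\langle e(u),e(v)\rangle=\frac{\deg u+\deg v-N(u,v)}{2g'\sqrt{\deg u\,\deg v}}.
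\end{equation}

Put $f_{ij}=(\Phi')^if\Phi^j$ for $i,j\ge0$. Since $\Phi$ and $\Phi'$ are bijective on points,
whether $f_{ij}=f_{kl}$ depends only on $(i-k,j-l)$, and the differences for which equality
holds form a subgroup of $\ZZ^2$. Let $\GG$ be the quotient, written multiplicatively, and let
$L,R\in\GG$ be the images of $(1,0),(0,1)$. By hypothesis $L\ne R$. Comparing degrees, we see
that there is a homomorphism $\chi:\GG\to\RR_{>0}$ with $\chi(L)=q'$ and $\chi(R)=q$. Put
$|w|=\max(\chi(w),\chi(w)^{-1})$.

The maps $\alpha\mapsto\Phi'_*\alpha/q'$ and $\alpha\mapsto\alpha\Phi_*/q$ are commuting
isometries. So
\[
t(L^{i-k}R^{j-l})=\langle e(f_{ij}),e(f_{kl})\rangle
\]
defines a positive definite function on $\GG$, with $t(1)=1$ and $t(w)=t(w^{-1})$. By
\eqref{lef},
\begin{equation}\label{t1}
t(w)\le|w|/g'\qquad(w\ne1).
\end{equation}
For $k\ge1$, the maps $f$ and $f\Phi^k$ agree at the fixed points of $\Phi$, and there are at
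least $d(q-1)(g'-1)$ of these. The maps $f$ and $\Phi'f$ agree on the pullback of the fixed
divisor of $\Phi'$, which has degree at least $d(q'-1)(g'-1)$. So \eqref{lef} also gives
\begin{equation}\label{t2}
t(R^k)\le\frac{|R^k|}{g'}-\frac{q-1}{2q^k}\quad(k\ge1),\qquad
t(L)\le\frac{|L|}{g'}-\frac{q'-1}{2q'}.
\end{equation}
We test the inequality $Q(x):=\sum_{u,v\in\GG}x(u)x(v)t(uv^{-1})\ge0$ on two finitely
supported functions $x\ge0$.

(a) Put $\kappa(R^k)=(q-1)/(2q^{|k|})$ for $k\ne0$, and $\kappa=0$ elsewhere. Then
$\sum\kappa=1$, so
\[
\EE(x):=\sum_ux(u)^2-\sum_{u,v}x(u)x(v)\kappa(uv^{-1})
=\frac12\sum_{u,v}\kappa(uv^{-1})\big(x(u)-x(v)\big)^2.
\]
If $L=R^k$ then $k\ge2$, so in any case $\kappa(L)\le\frac18$. On the other hand
$(q'-1)/(2q')\ge\frac14$. Let $\rho$ be the maximum of $|uv^{-1}|$ for $u,v$ in the support
of $x$. Then \eqref{t1} and \eqref{t2} give
\[
0\le Q(x)\le\EE(x)-\frac14\sum_ux(u)x(Lu)+\frac{\rho}{g'}\Big(\sum_ux(u)\Big)^2.
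\]
Let $m=192$. Put $y(R^k)=\max(0,1-|k|/m)$, and $y=0$ off the powers of $R$. Since
$\sum_u(y(R^ju)-y(u))^2\le2j^2/m$, we have
\[
\EE(y)\le\frac1m\sum_{j\ge1}\frac{(q-1)j^2}{q^j}=\frac{q(q+1)}{m(q-1)^2}\le\frac6m.
\]
Take $x(u)=y(u)+y(L^{-1}u)$. Then $\EE(x)\le24/m=\frac18$, $x(1)x(L)\ge1$, $\sum x=2m$ and
$\rho\le\max(q,q')^{2m}$. Hence $g'\le32m^2\max(q,q')^{384}$, and $32m^2<2^{21}$.

(b) The set $\Sigma=\{L,R,L^{-1},R^{-1}\}$ has four elements. Let $x_0$ be the indicator
function of $\{1,LR^{-1}\}$, and put $x_1(u)=\sum_{s\in\Sigma}x_0(su)$. The function $x_1$
takes integer values, $\sum x_1=8$ and $x_1(L)=2$. So $N:=\sum x_1^2\ge10$. We have $\chi=1$
on the support of $x_0$, and $\chi=q^{\pm1}$ on the support of $x_1$. For
$x=x_0+\frac12x_1$ it follows that
\[
\sum x=6,\qquad\sum x^2=2+\frac N4,\qquad\sum_{uv^{-1}\in\Sigma}x(u)x(v)\ge N,\qquad\rho\le q^2.
\]
Since $(q-1)/(2q)\ge\frac{15}{32}$, inequalities \eqref{t1} and \eqref{t2} give
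\[
0\le Q(x)\le2+\frac N4-\frac{15N}{32}+\frac{36q^2}{g'}\le-\frac3{16}+\frac{36q^2}{g'}.\qedhere
\]
\end{proof}

\section{Reduction of Shimura curves}

Let $\G$ be a congruence group of genus $g\ge2$, and let $\fp$ be a good prime of norm $q$.
A superscript $\fp$ denotes the component away from $\fp$, so that $K=\OO^1_\fp\times K^\fp$.
Put
\[
\Delta^1=\{b\in B^1:b^\fp\in K^\fp\},\qquad\Delta=\G\cdot P(\Delta^1).
\]
Since $\G$ normalizes $\Delta^1$, the set $\Delta$ is a group. It acts on the tree of
$B^1_\fp\cong\SL_2(F_\fp)$, preserving the parity of vertices, and $\G$ is the stabilizer
$\Delta_x$ of the vertex $x$ corresponding to $\OO_\fp$. By strong approximation, $\Delta^1$
is dense in $B^1_\fp$. Choose a neighbor $y$ of $x$, and let $X=X_\G$, $Y$ and $Z$ be the
curves attached to $\Delta_x$, $\Delta_y$ and $\Delta_x\cap\Delta_y$. The maps $Z\to X$ and
$Z\to Y$ have degree $q+1$. Let $T$ be the push-forward of $Z$ to a cycle on $X\times Y$, and
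let $H=T^t\circ T$. This is a correspondence on $X$ of degree $(q+1)^2$. For $z\in\HH^2$ it is
given by
\begin{equation}\label{H}
H[z]=(q+1)[z]+\sum_{\G\alpha}[\alpha z],
\end{equation}
where the sum is over the cosets $\G\alpha\subset\Delta$ for which $\alpha x$ is at distance
$2$ from $x$.

We use the Eichler--Shimura congruence relation in the following form. See \cite{Mo} and
\cite[Section 10]{Ca} when $B$ is a division algebra, and \cite{DR} when $B=M_2(\QQ)$.

\begin{theorem}\label{ES}
Let $U=\OO_\fp^\times\times U^\fp$ be a compact open subgroup of $\hat B^\times$, with $U^\fp$
sufficiently small. The canonical model over $F$ of the compactified Shimura curve of level
$U$ has a smooth projective model over $\fo_\fp$. On its special fibre, the Hecke
correspondence at $\fp$ is the sum of the graph of the $q$-power Frobenius and the transpose
of this graph, up to composing each summand with an automorphism.
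\end{theorem}

Fix a place $v$ of $\overline\QQ\subset\CC$ above $\fp$, and denote reduction at $v$ by a bar.
The next lemma is essentially due to Ihara \cite{Ih1,Ih2}. We include a proof, since $\G$ may
have torsion and need not lie in $P(\OO^\times)$.

\begin{lemma}\label{reduce}
The curves $X,Y$ and the cycle $T$ are defined over $\overline\QQ$, and the curves have good
reduction at $v$. There is an Ihara map $\Phi$ of norm $q$ on $\bar X$ such that $H$ induces
the endomorphism $2q+\Phi_*+\Phi^*$ of the Jacobian of $\bar X$.
\end{lemma}

\begin{proof}
Choose a compact open subgroup $V$ of $(\hat B^\times)^\fp$ whose elements of reduced norm $1$
lie in $K^\fp$. The squares of the elements of $\fo^\times\cap V$ have finite index in
$\fo^\times$. By Chevalley's theorem \cite{Ch}, they include all the units congruent to $1$
modulo some ideal $\mathfrak m$ prime to $\fp$. Take $U^\fp\le V$ as in Theorem~\ref{ES}, with
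reduced norms congruent to $1$ modulo $\mathfrak m$. Since $K^\fp$ is compact and
$P(\Delta^1)$ has finite index in $\Delta$, the group $U^\fp$ has finitely many conjugates
under $\Delta$. We replace it by their intersection. Put
\[
\Delta_U=P\{b\in B^+:\ b^\fp\in U^\fp,\ \nrd b\text{ is a unit at }\fp\}.
\]
For such an element $b$ we have $\nrd b=u^2$ with $u\in\fo^\times\cap V$, so
$b/u\in\Delta^1$. Thus $\Delta_U$ is a normal subgroup of finite index in $\Delta$.

Define $X_U,Y_U,Z_U,T_U$ as above, with $\Delta_U$ in place of $\Delta$. Then $X_U$ and $Y_U$
are geometric components of the Shimura curve of level $U$, and $T_U$ is the restriction of
the Hecke correspondence to $X_U$. By Theorem~\ref{ES},
\[
\bar T_U=\gr(\phi_U)+\gr(\psi_U)^t,
\]
where $\phi_U:\bar X_U\to\bar Y_U$ and $\psi_U:\bar Y_U\to\bar X_U$ are purely inseparable of
degree $q$.

By strong approximation, $\Delta_U$ is transitive on the edges of the tree. So the finite
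group $G=\Delta/\Delta_U$ acts faithfully and compatibly on $X_U,Y_U,Z_U$, with quotients
$X,Y,Z$. The first three curves have genus at least $2$. Hence these actions are defined over
$\overline\QQ$, and the actions on $X_U$ and $Y_U$ extend to the smooth models and remain
faithful on the special fibres. The quotients of the models by $G$ are smooth (see
\cite[Section 10.3]{Liu} for these facts), and by comparing degrees their special fibres are
$\bar X_U/G$ and $\bar Y_U/G$. The two components of $\bar T_U$ have different bidegrees, so
each is $G$-invariant. Thus $\phi_U,\psi_U$ descend to purely inseparable maps $\phi,\psi$ of
degree $q$. Pushing forward and dividing by $|G|$, we get
\[
\bar T=\gr(\phi)+\gr(\psi)^t.
\]
Put $\Phi=\psi\phi$. Then $H$ induces $(\phi^*+\psi_*)(\phi_*+\psi^*)=2q+\Phi_*+\Phi^*$.

The components of $\bar T$ are smooth of genus $g$. They meet transversally, in as many points
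as $\Phi$ has fixed points, say $N$. As $\bar T$ is reduced, $Z$ is the normalization of $T$.
The arithmetic genus is preserved by reduction, so the Riemann--Hurwitz formula for $Z\to X$
gives
\[
2g-1+N=p_a(T)\ge g(Z)\ge(q+1)(g-1)+1.
\]
Hence $N\ge(q-1)(g-1)$.
\end{proof}

\begin{lemma}\label{criterion}
There is an absolute constant $A$ with the following property. Let $\G,\G'$ be congruence
groups over $F,F'$, and let $g'$ be the genus of $\G'$. Let $v$ be a place of $\overline\QQ$
lying above good primes for $\G$ and $\G'$, of norms $q$ and $q'$. Suppose that
$g'>\max(q,q')^{410}$, or that $q=q'$ and $g'>Aq^2$. Then every non-constant holomorphic map
$f:X_\G\to X_{\G'}$ is modular.
\end{lemma}

\begin{proof}
Take $A=16^{410}$, and mark the objects attached to $\G'$ with a prime. Let $d=\deg f$. The
Riemann--Hurwitz formula gives $g-1\ge d(g'-1)$. By the theorem of de Franchis there are only
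finitely many such maps $f$, so $f$ is defined over $\overline\QQ$. By the N\'eron mapping
property of the Jacobian of $X'$, it reduces to a map $\bar f:\bar X\to\bar X'$, again of
degree $d$.

Lemma~\ref{frob} now shows that $\bar f\Phi=\Phi'\bar f$. In particular $q=q'$. Since
$\Phi^*=q^2\Phi_*^{-1}$, and similarly for $\Phi'$, we also have
$\bar f_*\Phi^*=(\Phi')^*\bar f_*$. Reduction is injective on homomorphisms of abelian
varieties. So by Lemma~\ref{reduce}, $f_*H$ and $H'f_*$ induce the same homomorphism of
Jacobians.

Thus for $P_1,P_2\in X$, the effective divisors
\[
f_*H(P_1)+H'(fP_2)\qquad\text{and}\qquad H'(fP_1)+f_*H(P_2)
\]
are linearly equivalent. Their degree $2(q+1)^2$ is less than $\gon(X')$ by \eqref{gon}, since
$g'>192q^2$. So they are equal. Given $P_1$, choose $P_2$ so that $f_*H(P_2)$ is disjoint from
$f_*H(P_1)$. We obtain the equality of divisors
\begin{equation}\label{commute}
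f_*H(P_1)=H'(fP_1).
\end{equation}

Pull back the hyperbolic metric of $\HH^2/\G'$ by the map $z\mapsto f[z]$. The result is
$\omega$ times the hyperbolic metric of $\HH^2$, where the function $\omega$ is
$\G$-invariant, and is positive and continuous outside a discrete set. Since $\Delta^1$ is
dense in $B^1_\fp$, some $\alpha\in\Delta$ translates the tree by distance $2$ along an axis
through $x$. Near a general point of $\HH^2$, write $f[z]=[\tilde f(z)]$ with $\tilde f$
holomorphic. By \eqref{H} and \eqref{commute}, $f[\alpha z]=[\alpha'\tilde f(z)]$ for one of
finitely many $\alpha'\in\Delta'$, and by analyticity one $\alpha'$ serves for all nearby $z$.
Both $\alpha$ and $\alpha'$ are isometries, so $\omega$ is $\alpha$-invariant.

No non-zero power of $\alpha$ lies in the lattice $\G$, so $\langle\G,\alpha\rangle$ is not
discrete. The Lie algebra of its closure is normalized by the Zariski dense group $\G$, so
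$\langle\G,\alpha\rangle$ is dense in $\PSL_2(\RR)$. Hence $\omega$ is constant, and comparing
curvatures gives $\omega=1$. Therefore $\tilde f$ is the restriction of some
$\beta\in\PSL_2(\RR)$. By analytic continuation $f[z]=[\beta z]$ for all $z$, and it follows
that $\beta\G\beta^{-1}\le\G'$.
\end{proof}

\section{Finiteness of Shimura curves with exceptional automorphisms}

The prime found in Theorem~\ref{prime} is small enough for Lemma~\ref{criterion}, and this
gives the main theorem.

\begin{theorem}\label{main}
Up to conjugacy, there are only finitely many congruence groups $\G<\PSL_2(\RR)$, over all
totally real fields, for which $\Aut(X_\G)\ne N(\G)/\G$.

More generally, there are absolute constants $g_0$ and $\epsilon>0$ with the following
property. If $\G,\G'$ are congruence groups over the same field and $\G'$ has genus
$g'\ge g_0$, then every non-constant holomorphic map $X_\G\to X_{\G'}$ of degree at most
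$(g')^\epsilon$ is modular.
\end{theorem}

\begin{proof}
We begin with the second statement, taking $\epsilon$ from Theorem~\ref{prime} and
$g_0\ge\max(M_0,2)$. Suppose that $f$ has degree $d\le(g')^\epsilon$. The genus $g$ of $\G$ is
at least $g'$. By \eqref{gon},
\[
\tfrac3{32}(g-1)\le\gon(X_\G)\le d\gon(X_{\G'})\le d(g'+1),
\]
so $g\le17(g')^{1+\epsilon}$. By Theorem~\ref{prime}, there is a prime which is good for both
groups and whose norm $q$ satisfies
\[
q^2\le g^{1-\epsilon}\le17\,(g')^{1-\epsilon^2}.
\]
If $g_0$ is large enough then $g'>Aq^2$. Lemma~\ref{criterion}, applied at any place above
this prime, shows that $f$ is modular.

In particular, if $X_\G$ has an exceptional automorphism then its genus is less than $g_0$. By
Theorem~\ref{spectral}, $\Area(\HH^2/\G)\le128\pi g_0/3$. Borel's theorem
\cite[Theorem 8.2]{Bo} says that the arithmetic Fuchsian groups of bounded covolume fall into
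finitely many conjugacy classes, and the first statement follows.
\end{proof}

\section{Conclusion}

A maximal arithmetic Fuchsian group is a congruence group \cite{LMR}, and is its own
normalizer. So with finitely many exceptions, its curve has no non-trivial automorphism at all.
The two groups in Theorem~\ref{main} are not assumed to come from the same quaternion algebra.
Thus in genus at least $g_0$, the Riemann surface $X_\G$ and the field $F$ together determine
$\G$ up to conjugacy.

We have not computed $g_0$, since Theorem~\ref{prime} was proved by passing to a limit. For a
given curve, Lemma~\ref{frob}(b) and the proof of Lemma~\ref{criterion} give an explicit test:
there is no exceptional automorphism if some good prime has norm $q\ge16$ with $192q^2<g$.

When the fields are allowed to differ, the same method gives the following.

\begin{theorem}\label{twofields}
There is an absolute constant $C_1$ with the following property. Let $\G,\G'$ be congruence
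groups of genera $g,g'\ge2$, over fields of degree at most $n$. If
$g'\ge(n+\log g)^{C_1n}$, then every non-constant holomorphic map $X_\G\to X_{\G'}$ is
modular. In particular, if such a map exists then the two fields are equal.
\end{theorem}

\begin{proof}
If there is such a map then $g'\le g$. By \eqref{crude} and Chebyshev's estimate, some rational
prime $p\le C_0(n+\log g)$ lies under no prime of $S(\G)$ or $S(\G')$. At any place above $p$
we have $\max(q,q')\le p^n$. So Lemma~\ref{criterion} applies if $C_1$ is large. A modular map
makes the groups commensurable up to conjugacy, so their invariant trace fields agree.
\end{proof}

Hence among congruence groups over fields of bounded degree, only finitely many pairs of
distinct conjugacy classes give isomorphic curves. To remove the bound on the degree, one would
need a single place of $\overline\QQ$ at which both fields have a good prime of small norm.
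Lemma~\ref{zeta} treats one field at a time, and we have not been able to prove the following.

\begin{conjecture}
There is an absolute constant $g_1$ such that a compact Riemann surface of genus at least $g_1$
is isomorphic to $X_\G$ for at most one conjugacy class of congruence groups $\G$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Ab} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves},
Internat. Math. Res. Notices (1996), 1005--1011.

\bibitem{APS} N. Ad\v{z}aga, O. P\u{a}durariu and F. Saia, \emph{Unexpected isogenies and
isomorphisms between quotients of modular and Shimura curves}, arXiv:2611.36132.

\bibitem{Ag} I. Agol, \emph{Finiteness of arithmetic Kleinian reflection groups}, Proceedings
of the International Congress of Mathematicians (Madrid, 2006), Vol. II, 951--960.

\bibitem{BH} M. Baker and Y. Hasegawa, \emph{Automorphisms of $X_0^*(p)$}, J. Number Theory
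\textbf{100} (2003), 72--87.

\bibitem{Bo} A. Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds},
Ann. Scuola Norm. Sup. Pisa \textbf{8} (1981), 1--33.

\bibitem{Ca} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio
Math. \textbf{59} (1986), 151--230.

\bibitem{Ch} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan
\textbf{3} (1951), 36--44.

\bibitem{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes
elliptiques}, Lecture Notes in Math. 349, Springer, 1973, 143--316.

\bibitem{De} L. Demb\'el\'e, \emph{An intriguing hyperelliptic Shimura curve quotient of genus
$16$}, arXiv:1906.06772.

\bibitem{DLM1} V. Dose, G. Lido and P. Mercuri, \emph{Automorphisms of Cartan modular curves of
prime and composite level}, arXiv:2005.09009.

\bibitem{DLM2} V. Dose, G. Lido and P. Mercuri, \emph{Automorphisms of general modular curves},
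arXiv:2610.08998.

\bibitem{DV} V. Drinfeld and S. Vl\u{a}du\c{t}, \emph{Number of points of an algebraic curve},
Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\bibitem{DuV} D. Dummit and J. Voight, \emph{The $2$-Selmer group of a number field and
heuristics for narrow class groups and signature ranks of units}, Proc. London Math. Soc.
\textbf{117} (2018), 682--726.

\bibitem{El} N. Elkies, \emph{The automorphism group of the modular curve $X_0(63)$},
Compositio Math. \textbf{74} (1990), 203--208.

\bibitem{HP} E. Hallouin and M. Perret, \emph{A unified viewpoint for upper bounds for the
number of points of curves over finite fields via Euclidean geometry and semi-definite
symmetric Toeplitz matrices}, Trans. Amer. Math. Soc. \textbf{372} (2019), 5409--5451.

\bibitem{Ha} M. Harrison, \emph{A new automorphism of $X_0(108)$}, arXiv:1108.5595.

\bibitem{Ih1} Y. Ihara, \emph{Some remarks on the number of rational points of algebraic curves
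over finite fields}, J. Fac. Sci. Univ. Tokyo \textbf{28} (1981), 721--724.

\bibitem{Ih2} Y. Ihara, \emph{Shimura curves over finite fields and their rational points},
Contemp. Math. \textbf{245} (1999), 15--23.

\bibitem{KM} M. Kenku and F. Momose, \emph{Automorphism groups of the modular curves $X_0(N)$},
Compositio Math. \textbf{65} (1988), 51--80.

\bibitem{KR} A. Kontogeorgis and V. Rotger, \emph{On the non-existence of exceptional
automorphisms on Shimura curves}, Bull. London Math. Soc. \textbf{40} (2008), 363--374.

\bibitem{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the
Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69}
(1982), 269--291.

\bibitem{Liu} Q. Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press,
2002.

\bibitem{LMR} D. Long, C. Maclachlan and A. Reid, \emph{Arithmetic Fuchsian groups of genus
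zero}, Pure Appl. Math. Q. \textbf{2} (2006), 569--599.

\bibitem{MPSS} P. Mercuri, O. Padurariu, F. Saia and C. Stirpe, \emph{Point counts,
automorphisms, and gonalities of Shimura curves}, arXiv:2507.15992.

\bibitem{Mo} Y. Morita, \emph{Reduction modulo $\mathfrak P$ of Shimura curves}, Hokkaido Math.
J. \textbf{10} (1981), 209--238.

\bibitem{Ogg} A. Ogg, \emph{\"Uber die Automorphismengruppe von $X_0(N)$}, Math. Ann.
\textbf{228} (1977), 279--292.

\bibitem{PS} J. Pertile and V. Starichkova, \emph{On Lenstra's criterion for norm-Euclideanity
of number fields and properties of Dedekind zeta-functions}, arXiv:2412.05568.

\bibitem{Ri} K. Ribet, \emph{On $\ell$-adic representations attached to modular forms}, Invent.
Math. \textbf{28} (1975), 245--275.

\bibitem{TV} M. Tsfasman and S. Vl\u{a}du\c{t}, \emph{Infinite global fields and the
generalized Brauer--Siegel theorem}, Mosc. Math. J. \textbf{2} (2002), 329--402.

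\bibitem{Vi} M.-F. Vign\'eras, \emph{Quelques remarques sur la conjecture
$\lambda_1\ge\frac14$}, Progr. Math. 38, Birkh\"auser, 1983, 321--343.

\bibitem{Zi} R. Zimmert, \emph{Ideale kleiner Norm in Idealklassen und eine
Regulatorabsch\"atzung}, Invent. Math. \textbf{62} (1981), 367--380.

\bibitem{Zo} P. Zograf, \emph{A spectral proof of Rademacher's conjecture for congruence
subgroups of the modular group}, J. Reine Angew. Math. \textbf{414} (1991), 113--116.

\end{thebibliography}

\end{document}
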